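\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Homogenization of the Navier-Stokes equations in perforated domains at large particle Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the Navier-Stokes equations with vanishing viscosity $\nu$ in $\R^3$, perforated by periodic or i.i.d.\ no-slip holes of size $\eps^\alpha$ and number density of order $\eps^{-3}$. Initial data and forces are required to converge strongly in $L^2$. Effective equations are known when the particle Reynolds number $\eps^\alpha/\nu$ is small. We prove that for spherical holes and $\nu\le\eps^{20\alpha}$ there is no effective equation in this framework. If the holes are spread over the whole space, a velocity field is a limit of solutions, for some such data, if and only if it satisfies the energy inequality. This holds for all $\alpha>4/3$ in the periodic and all $\alpha>2$ in the random case, so arbitrarily small holes can block the flow completely. In the opposite direction, for $\alpha>3/2$ we prove convergence to the Euler equations at every fixed particle Reynolds number, and even if it grows like $c|\log\eps|$.
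\end{abstract}

\section{Introduction}
A fluid that passes a cloud of small fixed particles feels a collective drag, and homogenization looks for a macroscopic law describing it. As long as viscosity dominates inertia on the scale of one particle, each particle obeys Stokes' law. The size of the total friction then selects one of three outcomes, as shown by Allaire \cite{Allaire} for fixed viscosity:
\begin{enumerate}
\item \emph{subcritical case:} the friction disappears in the limit,
\item \emph{critical case:} it survives as a linear Brinkman force,
\item \emph{supercritical case:} it dominates, and one obtains Darcy's law.
\end{enumerate}

For vanishing viscosity, the subcritical case in two dimensions is due to Lacave and Mazzucato \cite{LM}, and H\"ofer \cite{H} treated all three cases for periodic holes in $\R^3$. H\"ofer and H\"ubner-Rosenau extended the first two cases to random holes \cite{HH1} and to measure-valued limits \cite{HH2}. All these works need a small \emph{particle Reynolds number}, which is the ratio of particle size and viscosity. The same condition appears for a single shrinking obstacle in the work of Iftimie, Lopes Filho and Nussenzveig Lopes \cite{ILL} and in its recent extension \cite{HS}. Weakening it is the first open problem listed in \cite{ILL}, and \cite{H} asks for the effective behaviour of a perforated domain when it fails. Nonlinear filtration laws have been derived for stationary flows with holes comparable to their distance \cite{MPM}. For dilute holes one would similarly expect a quadratic drag law, and the Euler equations if the holes are small enough.

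In this work we show that this expectation is correct for small holes as long as the particle Reynolds number grows at most logarithmically. Our main result is that it fails completely once this number exceeds a certain power of the number density. Under the convergence assumptions on the data made in \cite{H,HH1}, we determine all possible limits in that regime. The energy inequality turns out to be the only restriction.

\subsection{Setting and Notation}
Let the reference particle $\mathcal T\subset\overline{B_1(0)}$ be the closure of a smooth domain, with connected complement. We set
\[
a=\eps^\alpha,\qquad \mathcal T_i^\eps=x_i^\eps+a\mathcal T,\qquad \Omega_\eps=\R^3\setminus\bigcup_i\mathcal T_i^\eps ,
\]
and usually write $x_i$ for $x_i^\eps$. We consider two models for the centres. In each, an open set $G$ describes where holes can be found.
\begin{itemize}
\item[(P)] The centres are the points of $\eps\Z^3$, $\alpha>4/3$ and $G=\R^3$.
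\item[(R)] The centres are $N=\eps^{-3}$ i.i.d.\ points with density $\rho\in L^\infty(\R^3)$, and $\alpha>2$. On every compact subset of $G$, the density $\rho$ has a positive lower bound.
\end{itemize}
In case (R), a convergence statement means that there are events with probability tending to one such that the statement holds for every choice of configurations from these events.

Fix $T>0$. For a viscosity $\nu=\nu_\eps>0$ we study
\begin{equation}\label{NS}
\begin{aligned}
\partial_tu_\eps+(u_\eps\cdot\nabla)u_\eps-\nu\Delta u_\eps+\nabla p_\eps&=f_\eps&&\text{in }(0,T)\times\Omega_\eps,\\
\divg u_\eps&=0&&\text{in }(0,T)\times\Omega_\eps,\\
u_\eps&=0&&\text{on }(0,T)\times\partial\Omega_\eps,\\
u_\eps(0)&=u_{0,\eps}&&\text{in }\Omega_\eps .
\end{aligned}
\end{equation}
Velocities and forces are extended by zero to $\R^3$. We write $\norm\cdot$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(\R^3)$, $H$ for the subspace of divergence-free fields and $\mathsf P$ for the orthogonal projection onto $H$. We abbreviate $L^pL^2=L^p(0,T;L^2(\R^3))$. A \emph{Leray solution} is a weak solution, weakly continuous in $L^2$, such that for all $t\in[0,T]$
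\begin{equation}\label{Leray}
\tfrac12\norm{u_\eps(t)}^2+\nu\int_0^t\norm{\nabla u_\eps}^2\dd s\le\tfrac12\norm{u_{0,\eps}}^2+\int_0^t(f_\eps,u_\eps)\dd s .
\end{equation}
We call a solution \emph{regular} if $u_\eps\in C_c^\infty([0,T]\times\Omega_\eps)$ and $f_\eps,\nabla p_\eps\in L^2((0,T)\times\Omega_\eps)$. By weak-strong uniqueness, a regular solution is the only Leray solution with its data.

\begin{thm}\label{thm:main}
Assume (P), or (R) with $G=\R^3$. Let $\mathcal T=\overline{B_1(0)}$ and $0<\nu\le\eps^{20\alpha}$. Let $u_0\in H$ and $f\in L^2L^2$. For a map $u:[0,T]\to L^2(\R^3)$ the following are equivalent.
\begin{itemize}
\item[(a)] There are $u_{0,\eps}\to u_0$ in $L^2(\R^3)$, $f_\eps\to f$ in $L^2L^2$ and Leray solutions of \eqref{NS} such that $u_\eps(t)\rightharpoonup u(t)$ in $L^2(\R^3)$, uniformly in $t$, as $\eps\to0$.
\item[(b)] The map $u$ is weakly continuous with values in $H$, $u(0)=u_0$, and
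\begin{equation}\label{energy}
\tfrac12\norm{u(t)}^2\le\tfrac12\norm{u_0}^2+\int_0^t(f,u)\dd s\qquad\text{for all }t\in[0,T].
\end{equation}
\end{itemize}
If (b) holds, the solutions $u_\eps$ can be chosen regular. If \eqref{energy} is an equality for all $t$, they can moreover be chosen to converge strongly in $C([0,T];L^2(\R^3))$.
\end{thm}

For example, if $u_0=0$, then $u\equiv0$ is a strong limit for every force $f$. If $f=0$, every continuous curve of constant energy starting at $u_0$ is a strong limit. Without holes nothing of this kind can happen, since the limit then agrees with the smooth Euler solution as long as the latter exists.

The second theorem also applies to compactly supported densities, as considered in \cite{HH1}. It says that the holes can produce an arbitrary Coriolis force in the region they occupy.

\begin{thm}\label{thm:Coriolis}
Assume (P) or (R), and let $\mathcal T=\overline{B_1(0)}$ and $0<\nu\le\eps^{20\alpha}$. Let $b\in L^\infty((0,T)\times\R^3;\R^3)$ vanish outside $(0,T)\times G$. Let $u\in C^1([0,T];H\cap H^3(\R^3))$ solve
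\begin{equation}\label{Coriolis}
\partial_tu+(u\cdot\nabla)u+b\times u+\nabla p=f
\end{equation}
with $f,\nabla p\in L^2L^2$. Then there are regular solutions of \eqref{NS} with $f_\eps\to f$ in $L^2L^2$ and $u_\eps\to u$ in $C([0,T];L^2(\R^3))$.
\end{thm}

Take a divergence-free $u_0\in C_c^\infty(G)$ that is not a steady Euler flow. Then $u\equiv u_0$ solves \eqref{Coriolis} with $f=0$, $b=-\curl u_0$ and $p=-|u_0|^2/2$. Hence the subcritical theorems of \cite{H,HH1}, which assume $\nu\sim\eps^\gamma$ with $\gamma\le\alpha$, are false for $\gamma\ge20\alpha$.

On the other hand, the particle Reynolds number $a/\nu$ need not be small.

\begin{thm}\label{thm:Euler}
Let $\mathcal T$ be any reference particle, $a\le1/2$ and $\nu\le1$. Let the centres be any points with mutual distances at least $4a$, such that each unit ball contains at most $n$ of them. Let $u\in C^1([0,T];H\cap H^4(\R^3))$ solve the Euler equations, that is \eqref{Coriolis} with $b=0$, where $f,\nabla p\in L^1L^2$. Then every Leray solution of \eqref{NS} satisfies
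\[
\sup_{t\le T}\norm{(u_\eps-u)(t)}^2\le C\Big(\norm{u_{0,\eps}-u(0)}^2+\norm{f_\eps-f}_{L^1L^2}^2+\nu^2+n\,a\,\nu\,e^{Ca/\nu}\Big),
\]
where $C$ depends only on $\mathcal T$, $T$ and $\norm u_{C^1([0,T];H^4)}$.
\end{thm}

In (P) and (R) we have $n\lesssim\eps^{-3}$. For $\alpha>3/2$ and $\nu=\mu_0\eps^\alpha$ we thus obtain the Euler equations for every $\mu_0>0$, whereas \cite{H,HH1} need $\mu_0$ large. One may even let $1/\mu_0=c|\log\eps|$ with $c<(2\alpha-3)/C$. For a single obstacle in $\R^3$, the condition $a\le c\nu$ of \cite{ILL} is relaxed to $a\le c\nu|\log\nu|$.

Let us state what is not proved here. In Theorems \ref{thm:main} and \ref{thm:Coriolis} the forces $f_\eps$ are part of the construction, and we make no claim about the case $f_\eps=f$ or about typical solutions. These theorems show that a drag law at very large particle Reynolds number requires more than convergence of the data in the energy norms. The exponent $20$ is not optimised, and the range between logarithmic and large polynomial Reynolds numbers remains open. So does the case of a single obstacle beyond Theorem \ref{thm:Euler}.

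\subsection{Informal derivation}
At large Reynolds number, a particle of size $a$ in a stream of speed $V$ feels a force of order $a^2V^2$. For $V\sim1$ the total force density is $\eps^{2\alpha-3}$, which suggests that the holes are invisible for $\alpha>3/2$. However, the energy does not control the speed near a hole. The force $a^2V^2=\eps^3$ that is needed for a macroscopic effect costs only the energy $a^3V^2=a\eps^3$ per hole. The difficulty is to transmit this force from the scale $a$ to the scale $\eps$ by an almost exact solution.

Consider a layer of thickness $h$ around a closed surface, in which the fluid moves along geodesics with speed $h^{-1/2}$. The acceleration is normal to the surface and of size $1/h$. It is balanced by a pressure that jumps by an amount of order one across the layer. All other terms are bounded, hence of size $h^{1/2}$ in $L^2$. The layer therefore acts like a shell under compression. We give it the shape of a drop whose conical tip is wrapped around a hole. The shell then carries a load distributed over the enclosed fluid and passes it on to the hole. Its energy is force times diameter, that is $\eps^4$. Thus $\eps^{-3}$ shells can keep a region of fluid at rest against a force of order one, and their total energy is only of order $\eps$.

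Such a region behaves like a solid body. We arrange these bodies as thin rods and put a small circulation around each. The Kutta-Joukowski lift on the rods adds up to the force $b\times u$. Coriolis forces do no work, and it turns out that they preserve nothing except the energy.

\subsection{Elements of the proof}
The main new ingredient is the shell of Lemma \ref{lem:shell}. It is localised by multiplying a flow with a function of a first integral, as in the compactly supported Euler flows of Gavrilov \cite{Gav} and Constantin, La and Vicol \cite{CLV}. Its force balance is, up to sign, the one familiar from geodesically wound pressure vessels. Where the fluid moves, we let it pass the holes as a potential flow, and we restore the no-slip condition in an artificial boundary layer in the spirit of Kato \cite{Kato}.

The lift on small bodies with circulation is known as a source of gyroscopic forces in two dimensions, see \cite{MS}. To pass from Theorem \ref{thm:Coriolis} to Theorem \ref{thm:main} we regard $b$ as a control. We verify a bracket condition of Chow-Rashevskii type and generate the brackets by fast oscillations as in \cite{KJ}. Geometric control was applied to fluids by Agrachev and Sarychev \cite{AS}. The idea that forces which are small in the energy norm can have a large effect on an ideal fluid goes back to Shnirelman \cite{Shn}. In his work the effect builds up over long times, while here the time interval is fixed.

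Theorem \ref{thm:Euler} follows from the relative energy argument of \cite{ILL,H}, with a corrector based on Hopf's logarithmic cut-off \cite{Hopf}.

Section \ref{sec:corr} contains the correctors. In Section \ref{sec:prob} we place the shells among the holes, and in Section \ref{sec:proof} we prove the theorems.

\section{Corrector estimates}\label{sec:corr}
Throughout, $\chi$ is a fixed smooth nondecreasing function with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the small parameters at hand. The first lemma concerns a single ball $B_a=B_a(0)$.

\begin{lemma}\label{lem:shell}
There are a ball $B_*$ centred at $0$, an open set $\mathcal D\Subset B_*$ whose boundary $\Sigma$ is a null set containing $0$, and a bounded vector field $g_0$ vanishing outside $\mathcal D$ with $\int g_0\dd x\neq0$, such that the following holds. For all small $a>0$ there are a divergence-free $w_a\in C_c^\infty(B_*\setminus\overline{B_a})$ and a Lipschitz function $p_a$ on $\R^3\setminus B_a$, supported in $B_*$, with
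\begin{equation}\label{shell1}
\norm{w_a}\lesssim1,\qquad\norm{\Delta w_a}\lesssim a^{-20},
\end{equation}
and, as $a\to0$,
\begin{equation}\label{shell2}
\sup_{x\in\supp w_a}\dist(x,\Sigma)\to0,\qquad
\norm{(w_a\cdot\nabla)w_a+\nabla p_a-g_0}_{L^2(\R^3\setminus B_a)}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Define a radius $R\sim a$ and two further small parameters by
\[
a=R(1-\sigma^2),\qquad\sigma=R^{7/2},\qquad h=R^{15/2}.
\]

\textit{Step 1: The profile.} Fix $A_1\in C_c^\infty((\frac1{32},\frac1{16}))$ with $\int A_1^2=1$, and let $A(q)=R^{-1}A_1(q/R^2)$. For $r>0$ and $Y\in\R$ we always set
\[
q=r^2-Y^2 .
\]
If $q\in\supp A$, then $r>R/6$ and $|Y|<r$. Moreover,
\begin{equation}\label{Ymeasure}
|\{Y:\ q\in\supp A\}|\lesssim R^2/r .
\end{equation}
Define
\begin{equation}\label{M}
M(r)=\int_\R A(q)^2\,\frac{Y^2}{r}\dd Y,\qquad\text{so that}\qquad M'(r)=\int_\R A(q)^2\,\frac q{r^2}\dd Y .
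\end{equation}
The second formula follows from $Y\partial_r(A^2)=-r\partial_Y(A^2)$ and an integration by parts. Changing variables, we find $M(r)=M_1(r/R)$, where
\[
M_1(r)=\int A_1(q)^2\,(1-q/r^2)_+^{1/2}\dd q .
\]
The function $M_1$ is smooth and nondecreasing. It vanishes near $0$ and is positive on $[\frac14,\infty)$. As $r\to\infty$, the $k$-th derivative of $M_1-1$ is $O(r^{-2-k})$.

\textit{Step 2: The surface.} Let $F=\frac12M_1(\frac12)\in(0,\frac12)$ and $I=[\frac R2,\frac R2+\sigma R]$. With $\chi_I(r)=\chi\big(\frac{r-R/2}{\sigma R}\big)$ we put
\[
S=(1-\chi_I)\frac rR+\chi_I\frac FM,\qquad z_R(r)=-R+\int_0^r\frac{S}{\sqrt{1-S^2}}\dd r' .
\]
For $r\ge R/2$ we have $F/M\le\frac12\le r/R$, with equalities at $r=R/2$. Hence $0\le S\le\min\{r/R,\frac12+\sigma\}$. On $I$ we have $|S-r/R|\lesssim\sigma$ and $|S^{(k)}|\lesssim\sigma^{1-k}R^{-k}$ for $k\ge1$. It follows that
\begin{equation}\label{gap}
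z_R\le-\sqrt{R^2-r^2}\ \text{ on }[0,R],\qquad
z_R=-\sqrt{R^2-r^2}+O(\sigma^2R)\ \text{ on }[0,\tfrac R2+\sigma R].
\end{equation}
As $R\to0$, the function $z_R$ converges to $z_0(r)=Fr/\sqrt{1-F^2}$, uniformly on $[0,2]$ and with all derivatives on $[\frac12,2]$.

Let $\Gamma_0$ be a smooth convex curve in the half-plane $\{(r,z):r\ge0\}$ that starts as the graph of $z_0$ over $[0,3]$ and returns to the axis along a horizontal segment. Let $\Gamma_R$ be obtained by replacing $z_0$ on $[0,2]$ with $z_R+\chi(r-1)(z_0-z_R)$. Rotating these curves about the $x_3$-axis gives the surface $\Sigma=\partial\mathcal D$, which has a conical tip at $0$, and a smooth surface $\Sigma_R=\partial\mathcal D_R$. By \eqref{gap}, $B_R\subset\mathcal D_R$.

Parametrise $\Gamma_R$ by arclength as $(r(s),z(s))$, starting from the bottom. Write $(r',z')=(\cos\beta,\sin\beta)$ and $\kappa=\beta'$. On the lower branch, for $r\le1$, we have $\sin\beta=S(r)$ and $\kappa=S'(r)$. Therefore, on all of $\Gamma_R$,
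\begin{equation}\label{curv}
r|\kappa|\lesssim1,\qquad r^2|\kappa'|\lesssim1+\sigma^{-1}\one_I,\qquad|\kappa''|\lesssim\sigma^{-2}R^{-3}.
\end{equation}
Here $\one_I$ is the indicator of the arc of the lower branch over $I$, which has length $O(\sigma R)$.

\textit{Step 3: The velocity.} Let $e_r,e_\theta,e_3$ be the cylindrical frame. The meridional tangent and the outer normal of $\Sigma_R$ are $\tau=\cos\beta\,e_r+\sin\beta\,e_3$ and $n=\sin\beta\,e_r-\cos\beta\,e_3$. We use the normal coordinates
\[
x=r(s)e_r+z(s)e_3+hYn\qquad\text{in the layer }\mathcal L=\{|Y|<r(s),\ r(s)>R/6\}.
\]
They are well defined because $\Sigma_R$ has a tubular neighbourhood of width $\gtrsim R\gg h$. In $\mathcal L$ we have $|x|\ge(1-h)R>a$. Set $\varrho=r+hY\sin\beta=r(1+O(h))$ and $J=1+h\kappa Y=1+O(h)$. Then
\[
\nabla=J^{-1}\tau\,\partial_s+h^{-1}n\,\partial_Y+\varrho^{-1}e_\theta\,\partial_\theta,\qquad\dd x=h\varrho J\dd s\dd Y\dd\theta .
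\]
We define
\[
w_a=h^{-1/2}A(q)\,W,\qquad W=\frac1\varrho\Big(Y\tau+\frac{hr\cos\beta}{J}\,n+\sqrt q\,e_\theta\Big).
\]
This field is smooth and compactly supported in $\mathcal L$, which gives the first claim in \eqref{shell2}. The operator $D=Y\partial_s+r\cos\beta\,\partial_Y$ satisfies $Dq=0$. Hence
\[
h^{1/2}\varrho J\divg w_a=\partial_s(AY)+\partial_Y(Ar\cos\beta)=A'(q)Dq=0 .
\]
Moreover, $W\cdot\nabla=(\varrho J)^{-1}D+\varrho^{-2}\sqrt q\,\partial_\theta$ annihilates $q$. Thus $(w_a\cdot\nabla)w_a=h^{-1}A^2(W\cdot\nabla)W$.

Let $W_0=(Y\tau+\sqrt q\,e_\theta)/r$. We have
\begin{gather*}
D\frac Yr=\frac{q\cos\beta}{r^2},\qquad D\frac{\sqrt q}r=-\frac{Y\sqrt q\cos\beta}{r^2},\qquad D\tau=-\kappa Yn,\\
\partial_\theta\tau=\cos\beta\,e_\theta,\qquad\partial_\theta e_\theta=-\cos\beta\,\tau-\sin\beta\,n .
\end{gather*}
In the following expression the $\tau$ and $e_\theta$ components therefore cancel, and we get
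\[
\Big(\frac1rD+\frac{\sqrt q}{r^2}\partial_\theta\Big)W_0=-kn,\qquad k=\frac{\kappa Y^2}{r^2}+\frac{q\sin\beta}{r^3}.
\]
Now $W=(1+h\frac Yr\sin\beta)^{-1}(W_0+hJ^{-1}\cos\beta\,n)$. By \eqref{curv}, the quantities $Y/r$, $\sqrt q/r$, $\beta$ and their images under $D$ are bounded, and $DJ=O(h/\sigma)=O(1)$. So $W_0$, $DW_0$ and $\partial_\theta W_0$ are bounded, while $W-W_0$ and its images under $D$ and $\partial_\theta$ are $O(h)$. Since $A^2\lesssim R^{-2}$, we conclude that
\begin{equation}\label{accel}
(w_a\cdot\nabla)w_a=-h^{-1}A^2k\,n+O(R^{-2}r^{-1})\qquad\text{in }\mathcal L .
\end{equation}
By \eqref{Ymeasure}, $\norm{w_a}^2\lesssim\iint A^2r\dd Y\dd s\lesssim1$. Further, $|w_a|\lesssim h^{-1/2}R^{-1}$, and each of the first two derivatives costs at most a factor $(hR^2)^{-1}$. Here we use \eqref{curv} and the fact that $q\sim R^2$ on the support. Since $|\mathcal L|\lesssim h$, we obtain $\norm{\Delta w_a}\lesssim h^{-2}R^{-5}=R^{-20}$. This proves \eqref{shell1}.

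\textit{Step 4: The pressure in the layer.} In $\mathcal L$ set
\[
p^{\rm lay}=-\int_Y^\infty A^2k\dd Y'\quad\text{for }Y>0,\qquad p^{\rm lay}=\int_{-\infty}^YA^2k\dd Y'\quad\text{for }Y<0,
\]
and extend it by zero. Its normal derivative cancels the leading term of \eqref{accel}. By \eqref{curv}, $|\partial_s(A^2k)|\lesssim R^{-4}(1+\sigma^{-1}\one_I)$. Then \eqref{Ymeasure} gives $|\partial_sp^{\rm lay}|\lesssim R^{-2}r^{-1}(1+\sigma^{-1}\one_I)$. Therefore
\begin{equation}\label{layererr}
\norm{(w_a\cdot\nabla)w_a+\nabla p^{\rm lay}}^2_{L^2(\R^3\setminus\Sigma_R)}\lesssim hR^{-4}\int(1+\sigma^{-2}\one_I)\dd s\lesssim hR^{-4}\Big(1+\frac R\sigma\Big)\lesssim R .
\end{equation}
By \eqref{M}, the inner trace of $p^{\rm lay}$ on $\Sigma_R$ exceeds the outer trace by
\[
\Pi=\int_\R A^2k\dd Y=\frac{\kappa M+M'\sin\beta}r .
\]

\textit{Step 5: The pressure inside.} It remains to extend $-\Pi$ from $\Sigma_R$ to $\mathcal D_R\setminus B_a$. On the lower branch, for $r\le1$, we have $\Pi=(MS)'/r$. By the choice of $S$, this vanishes for $\frac R2+\sigma R\le r\le1$. Also $\Pi=0$ on the horizontal top. So $\Pi$ consists of two separate parts.

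The first part lives on the cap $r\le\frac R2+\sigma R$. There it is a smooth function of $r$ that vanishes near $r=0$ and at the rim, and $|\Pi'|\lesssim R^{-3}(1+\sigma^{-1}\one_I)$. Writing $x=(x',x_3)$, we set $\pi^{\rm cap}(x)=-\Pi(|x'|)$ in the gap
\[
\Big\{|x'|<\tfrac R2+\sigma R,\quad z_R(|x'|)<x_3<-\sqrt{a^2-|x'|^2}\Big\},
\]
and $\pi^{\rm cap}=0$ elsewhere. This function is Lipschitz in $\mathcal D_R\setminus\overline{B_a}$. By \eqref{gap} the gap has thickness $O(\sigma^2R)$, so
\begin{equation}\label{caperr}
\norm{\nabla\pi^{\rm cap}}^2_{L^2(\mathcal D_R\setminus\overline{B_a})}\lesssim R^{-6}\,\sigma^2R\,(R^2+\sigma^{-2}\sigma R^2)\lesssim\sigma R^{-3}=R^{1/2}.
\end{equation}

The second part lives on an arc at a fixed distance from the axis. There $\Gamma_R\to\Gamma_0$ and $\Pi\to\kappa_0/r$ with all derivatives, where $\kappa_0$ is the curvature of $\Gamma_0$. We extend this part of $-\Pi$ constantly along normals and multiply by a fixed narrow cut-off in the normal variable. This gives $\pi_R\in C_c^\infty(\R^3)$ with $\pi_R\to\pi_0$ in $C^1$, where $\pi_0=-\kappa_0/r$ on $\Sigma$. We now define
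\[
p_a=p^{\rm lay}+\one_{\mathcal D_R}(\pi^{\rm cap}+\pi_R),\qquad g_0=\one_{\mathcal D}\nabla\pi_0 .
\]
The function $p_a$ has no jump across $\Sigma_R$, so it is Lipschitz outside $B_a$. The second claim in \eqref{shell2} follows from \eqref{layererr}, \eqref{caperr} and the convergence $\one_{\mathcal D_R}\nabla\pi_R\to g_0$ in $L^2$. Finally, $\sin\beta$ goes from $F$ to $0$ along $\Gamma_0$, whence
\[
\int g_0\cdot e_3\dd x=\int_\Sigma\pi_0\,n\cdot e_3\dd\mathcal H^2=2\pi\int_{\Gamma_0}\kappa_0\cos\beta\dd s=-2\pi F\neq0 .\qedhere
\]
\end{proof}

Next we turn a slip condition into a no-slip condition while keeping the acceleration bounded.

\begin{lemma}\label{lem:slip}
Let $\mathcal O\subset\R^3$ be open with smooth compact boundary, and let $d=\dist(\cdot,\partial\mathcal O)$. Let $w\in C^\infty([0,T]\times\overline{\mathcal O})$ be divergence-free and tangent to $\partial\mathcal O$. For small $h>0$ there is a smooth divergence-free $w^h$ with $w^h=0$ for $d\le h$, $w^h=w$ for $d\ge2h$, and
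\[
|w^h|+|\partial_tw^h|+|(w^h\cdot\nabla)w^h|+h^2|\nabla^2w^h|\le C\qquad\text{for }d\le2h .
\]
The constant depends only on $\mathcal O$ and on bounds for $w,\nabla w,\nabla^2w,\partial_tw$ near $\partial\mathcal O$.
\end{lemma}

\begin{proof}
Use coordinates $(y,d)$, where $y=(y^1,y^2)$ are local coordinates of the nearest boundary point. Let $J$ be the volume element and $w^1,w^2,w^d$ the components of $w$. With $\zeta(s)=s\chi(s-1)$, define $w^h$ by
\[
(Jw^{h,j})(y,d)=\zeta'(\tfrac dh)\,(Jw^j)\big(y,h\zeta(\tfrac dh)\big),\quad j=1,2,\qquad(Jw^{h,d})(y,d)=(Jw^d)\big(y,h\zeta(\tfrac dh)\big).
\]
This does not depend on the choice of $y$, and $\divg w^h=0$ by the chain rule. Since $w^d(y,0)=0$, we have $w^h=0$ for $d\le h$ and $w^{h,d}=O(h)$ for $d\le2h$. Derivatives in $t$ and $y$ are bounded, and each derivative in $d$ costs a factor $1/h$. In $(w^h\cdot\nabla)w^h$, this factor is multiplied by $w^{h,d}$.
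\end{proof}

The following lemma is a form of d'Alembert's paradox. Set $d_i=\min\{\eps,\min_{j\ne i}|x_i-x_j|\}$. We consider configurations for which
\begin{equation}\label{A}\tag{$\mathcal A$}
\inf_id_i\ge8a\qquad\text{and}\qquad\sup_{x\in\R^3}\sum_{x_i\in B_1(x)}a^6d_i^{-5}\to0\quad\text{as }\eps\to0 .
\end{equation}

\begin{lemma}\label{lem:dAlembert}
In the setting of Theorem \ref{thm:Coriolis}, assume \eqref{A}. Let $U\in C_c^\infty([0,T]\times\R^3)$ be divergence-free. There are regular solutions $U_\eps$ of \eqref{NS} with $U_\eps\to U$ in $C([0,T];L^2)$ whose forces converge to $\partial_tU+(U\cdot\nabla)U$ in $L^2L^2$. Moreover, $U_\eps(t,x)=0$ whenever $U(t)$ vanishes on $B_\eps(x)$.
\end{lemma}

\begin{proof}
Let $\xi=x-x_i$ and $U_i=U(t,x_i)$. The potential
\[
\Psi_i=\int_0^1\lambda\,\big(U(t,x_i+\lambda\xi)-U_i\big)\times\xi\dd\lambda
\]
satisfies $\curl\Psi_i=U-U_i$ and vanishes to second order at $\xi=0$. Let $\varphi\in C_c^\infty(B_{1/2})$ equal $1$ on $B_{1/4}$. In $\Omega_\eps$ put
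\[
V=U-\sum_i\curl\Big[\varphi\Big(\frac\xi{d_i}\Big)\frac{a^3\,U_i\times\xi}{2|\xi|^3}+\varphi\Big(\frac\xi{8a}\Big)\Psi_i\Big].
\]
The summands are supported in the disjoint balls $B_{d_i/2}(x_i)$, and $O(\eps^{-3})$ of them are nonzero. For $a\le|\xi|\le2a$ we have
\begin{equation}\label{potential}
V=\tfrac12\curl\big[(1-a^3|\xi|^{-3})\,U_i\times\xi\big],
\end{equation}
which is tangent to the hole. The dipole field $\curl(U_i\times\xi/|\xi|^3)$ is irrotational. Hence, in $B_{d_i/2}(x_i)\cap\Omega_\eps$,
\[
|V-U|+|\partial_t(V-U)|\lesssim a^3|\xi|^{-3},\qquad|\curl(V-U)|\lesssim a^3d_i^{-4}+\one_{\{|\xi|\le4a\}}.
\]
By \eqref{A} and $\eps^{-3}a^3\to0$, these quantities tend to zero in $L^2(\Omega_\eps)$, uniformly in $t$. As $V$ is bounded, so does
\[
(V\cdot\nabla)V-(U\cdot\nabla)U-\tfrac12\nabla(|V|^2-|U|^2)=\curl(V-U)\times V+\curl U\times(V-U).
\]

Now rescale each hole to the unit ball and apply Lemma \ref{lem:slip} to \eqref{potential} with $h=\eps^2$. Call the resulting field $U_\eps$. It differs from $V$ on a set of measure $O(\eps^{-1}a^3)$. On this set $U_\eps$, $V$ and their time derivatives are bounded, and their convective terms are $O(1/a)$. The additional errors therefore have squared $L^2$ norm $O(a/\eps)\to0$. Finally, $\nu|\Delta U_\eps|\lesssim\nu(a\eps^2)^{-2}\to0$, and the supports are uniformly bounded. The claim follows with the pressure $\frac12(|U|^2-|V|^2)$. The last assertion is clear from the construction.
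\end{proof}

The last corrector is only needed for Theorem \ref{thm:Euler}.

\begin{lemma}\label{lem:Hopf}
In the setting of Theorem \ref{thm:Euler} there is $L_0=L_0(\mathcal T)$ with the following property. For every $L\ge L_0$ there is a divergence-free $z\in C^1([0,T]\times\R^3)$, equal to $u$ near the holes, such that for all $t$
\begin{gather}
\norm z_{L^\infty}\lesssim e^L,\qquad\norm z^2+\norm{\partial_tz}^2+a^2\norm{\nabla z}^2\lesssim na^3e^{6L},\label{Hopf1}\\
\int_{\Omega_\eps}|z||v||\nabla v|\dd x\lesssim\frac aL\norm{\nabla v}^2\qquad\text{for all }v\in H_0^1(\Omega_\eps).\label{Hopf2}
\end{gather}
\end{lemma}

\begin{proof}
Choose $L_0\ge2$ such that $\partial\mathcal T$ has a tubular neighbourhood of width $2/L_0$. The function $\theta(s)=\chi(-L^{-1}\log(Ls))$ equals $1$ for $s\le e^{-L}/L$ and $0$ for $s\ge1/L$. It satisfies $s|\theta'|+s^2|\theta''|\lesssim1/L$. With $\delta_i=\dist(\cdot,\mathcal T_i^\eps)$ and $\xi=x-x_i$, let
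\[
z=\sum_i\curl\Big[\theta\Big(\frac{\delta_i}a\Big)\int_0^1\lambda\,u(t,x_i+\lambda\xi)\times\xi\dd\lambda\Big].
\]
The $i$-th summand is supported in $\{\delta_i\le a/L\}\subset B_{2a}(x_i)$, and these balls are disjoint. Let $m_i$ be the norm of $(u,\partial_tu)(t)$ in $C^2(B_1(x_i))$. The Sobolev embedding gives $m_i\lesssim1$ and $\sum_im_i^2\lesssim n$. In $B_{2a}(x_i)$ the integral is $O(am_i)$ and its gradient is $O(m_i)$. Therefore
\[
|z|+|\partial_tz|\lesssim m_i\min\Big\{e^L,\frac a{L\delta_i}\Big\},\qquad|\nabla z|\lesssim\frac{m_ie^{3L}}a .
\]
This gives \eqref{Hopf1}. Hardy's inequality along the normals yields $\int_{\{0<\delta_i<a/L_0\}}|v|^2\delta_i^{-2}\lesssim\int_{B_{2a}(x_i)}|\nabla v|^2$, and \eqref{Hopf2} follows.
\end{proof}

\section{Some probabilistic results}\label{sec:prob}
In this section we work in the setting of Theorem \ref{thm:Coriolis}. We say that a property holds \emph{with high probability} if it holds for all small $\eps$ in case (P), and on events with probability tending to one in case (R).

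\subsection{Distances between the holes}
\begin{lemma}\label{lem:dist}
Condition \eqref{A} holds with high probability.
\end{lemma}
\begin{proof}
In case (P) we have $d_i=\eps$, and the sum is $O(\eps^{6\alpha-8})$. In case (R), each difference $x_i-x_j$ has a density bounded by $\norm\rho_{L^\infty}$. Hence $\mathbb P[\min_id_i<8a]\lesssim N^2a^3=\eps^{3\alpha-6}$, and
\[
\mathbb E\Big[\sum_ia^6d_i^{-5}\one_{\{d_i\ge8a\}}\Big]\lesssim Na^6\Big(\eps^{-5}+N\int_{|x|\ge8a}|x|^{-5}\dd x\Big)\lesssim\eps^{6\alpha-8}+\eps^{4\alpha-6}\lesssim\eps^2 .
\]
By Markov's inequality, the full sum is at most $\eps$ with probability tending to one.
\end{proof}

\subsection{Placing the shells}
With $g_0$, $\Sigma$ and $B_*$ from Lemma \ref{lem:shell}, an \emph{atom} is a field
\[
g(y)=\mu\,\mathsf R\,g_0\big(\mathsf R^T(y-y_0)/\lambda\big),\qquad y_0\in\R^3,\quad\lambda,\mu>0,\quad\mathsf R\in SO(3).
\]
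It has the \emph{tip} $y_0$, the \emph{surface} $y_0+\lambda\mathsf R\Sigma$ and the \emph{ball} $y_0+\lambda\overline{B_*}$. Two shells must not cross, but one may lie inside another. This is enough to approximate a constant force.

\begin{lemma}\label{lem:atoms}
Let $e\in\R^3$ and $\delta>0$. There are finitely many atoms $g_k$, with balls contained in $(0,1)^3$ and pairwise disjoint surfaces, such that $\norm{e-\sum_kg_k}_{L^2((0,1)^3)}<\delta$.
\end{lemma}
\begin{proof}
There is $c\in(0,1)$ such that for every open cube $Q$ and every vector $e'\ne0$, some atom $g$ with ball in $Q$ satisfies
\[
\norm{e'-g}_{L^2(Q)}\le(1-c)\norm{e'}_{L^2(Q)} .
\]
Indeed, place the tip at the centre of $Q$ and let $\lambda$ be a small fixed multiple of the side length. Choose $\mathsf R$ such that $\int g$ is a positive multiple of $e'$, which is possible since $\int g_0\neq0$. Then take $\mu$ to be a small fixed multiple of $|e'|$.

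Suppose finitely many atoms have been chosen, with remainder $E=e-\sum_kg_k\neq0$. Their surfaces form a compact null set. So $E$ can be approximated in $L^2((0,1)^3)$ by step functions on finitely many disjoint cubes that avoid these surfaces. Adding one atom in each cube reduces the norm of the remainder by the factor $1-c/2$ and keeps the surfaces disjoint. We start with no atoms and repeat this finitely often.
\end{proof}

\begin{prop}\label{prop:cube}
Let $Q\subset G$ be a closed cube, $e\in\R^3$ and $\delta>0$. With high probability there are a divergence-free $w_\eps\in C_c^\infty(\mathring Q\cap\Omega_\eps)$ and $p_\eps\in H^1(\Omega_\eps)$ such that
\[
\norm{w_\eps}+\nu\norm{\Delta w_\eps}+\norm{(w_\eps\cdot\nabla)w_\eps+\nabla p_\eps-e\one_Q}_{L^2(\Omega_\eps)}\le\delta .
\]
\end{prop}
\begin{proof}
\textit{Step 1: Construction in good cells.} Take the atoms from Lemma \ref{lem:atoms} with accuracy $\delta/(4|Q|^{1/2})$. An atom depends continuously in $L^2$ on its parameters. So there is $\eta>0$ such that the conclusion of that lemma persists, with the surfaces a fixed distance apart, if each triple $(y_0,\lambda,\mathsf R)$ is changed by at most $\eta$.

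Fix $K\in\mathbb N$ and let $\ell=K\eps$. The \emph{cells} are the cubes $\ell(m+(0,1)^3)$, $m\in\Z^3$, that are contained in $Q$. They cover $Q$ up to a set of measure $O(\ell)$. We put a rescaled copy of the atoms into each cell, so that $\lambda$ becomes $\ell\lambda$ and $\mu$ is unchanged. Suppose the tip of such an atom has been moved to a centre $x_i$. We then associate with it
\[
w(x)=(\mu\ell\lambda)^{1/2}\,\mathsf R\,w_{a'}(y),\quad p(x)=\mu\ell\lambda\,p_{a'}(y),\qquad y=\frac{\mathsf R^T(x-x_i)}{\ell\lambda},\quad a'=\frac a{\ell\lambda}.
\]
Note that $a'\to0$. By \eqref{shell2} there is a deterministic $\omega_\eps\to0$ such that $\supp w\subset\Omega_\eps$, provided no centre other than $x_i$ lies within distance $\omega_\eps\ell$ of the surface. We call a cell \emph{good} if each of its atoms can be translated by at most $\eta\ell$ so that its tip is a centre and this condition holds.

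Let $w_\eps$ and $p_\eps$ be the sums of these fields over all atoms of all good cells. For small $\eps$ the velocities have disjoint supports, so their convective terms add up. Each summand is supported in its own cell, and each cell contains a fixed number of summands. Let $Q_{\rm bad}$ be the part of $Q$ not covered by good cells. Lemma \ref{lem:shell} and scaling give
\begin{gather*}
\norm{w_\eps}\lesssim\ell^{1/2}\to0,\qquad\nu\norm{\Delta w_\eps}\lesssim a^{20}\ell^{-3/2}(a/\ell)^{-20}\to0,\\
\norm{(w_\eps\cdot\nabla)w_\eps+\nabla p_\eps-e\one_Q}_{L^2(\Omega_\eps)}\le\frac\delta4+|e|\,|Q_{\rm bad}|^{1/2}+o(1),
\end{gather*}
uniformly in the configuration. It remains to ensure that $|e|\,|Q_{\rm bad}|^{1/2}\le\delta/2$.

\textit{Step 2: Periodic centres.} Choose $K>2/\eta$. After rescaling, every cell sees the same lattice $K^{-1}\Z^3$, and we can move each tip to a lattice point. For $y\ne0$ the map $(\lambda,\mathsf R)\mapsto\mathsf R^Ty/\lambda$ is a submersion, and $\Sigma$ is a null set. So after an arbitrarily small change of the parameters $(\lambda,\mathsf R)$, independent of $\eps$, no surface contains a lattice point other than its tip. Then all cells are good for small $\eps$.

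\textit{Step 3: Random centres.} Since $\rho$ is bounded below near $Q$, a given ball of radius $\eta\ell$ centred in $Q$ contains no centre with probability at most $e^{-cK^3}$. Now fix a cell and one of its atoms. Consider the event that there are $i\neq j$ such that $x_i$ lies in the cell and $x_j-x_i$ lies within distance $\omega_\eps\ell$ of $\ell\lambda\mathsf R\Sigma$. As $\Sigma$ is a compact null set, its probability is at most
\[
N^2\norm\rho_{L^\infty}^2\,\ell^3\,o(\ell^3)=o(1).
\]
Hence $\limsup_{\eps\to0}\mathbb E|Q_{\rm bad}|\le Ce^{-cK^3}$, with $C$ and $c$ independent of $K$. We apply Markov's inequality and let $K=K_\eps\to\infty$ sufficiently slowly.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:Coriolis} and \ref{thm:Euler}}\label{sec:proof}
Until the proof of Theorem \ref{thm:Euler}, we remain in the setting of Theorem \ref{thm:Coriolis}.

\begin{defi}
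A pair $(u,f)\in C([0,T];H)\times L^2L^2$ is \emph{attainable} if for every $\delta>0$, with high probability, \eqref{NS} has a regular solution with
\[
\sup_{t\le T}\norm{(u_\eps-u)(t)}+\norm{f_\eps-f}_{L^2L^2}\le\delta .
\]
\end{defi}
By a diagonal argument, $\delta$ may be replaced by some $\delta_\eps\to0$. The set of attainable pairs is closed. It is also invariant under adding a gradient $\nabla q\in L^2L^2$ to $f$, since $q$ can be absorbed in the pressure and the volume of the holes tends to zero locally.

The first two theorems rest on the following propositions. The first one says that no equation survives where the fluid is at rest.

\begin{prop}\label{prop:rest}
Let $Z\subset G$ be open, and let $U\in C_c^\infty([0,T]\times\R^3)$ be divergence-free with $U=0$ on $[0,T]\times Z$. Then $(U,\partial_tU+(U\cdot\nabla)U+g\one_Z)$ is attainable for every $g\in L^2L^2$.
\end{prop}

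\begin{prop}\label{prop:sphere}
Let $G=\R^3$. Let $u\in C^1([0,T];H)$ and $f\in C([0,T];H)$ satisfy $u(t)\ne0$ and $(\partial_tu-f,u)=0$ for all $t$. Then $(u,f)$ is attainable.
\end{prop}

Theorem \ref{thm:Coriolis} uses only Proposition \ref{prop:rest}. It enters the proof of Proposition \ref{prop:sphere}, which in turn gives Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:Coriolis}]
We have to show that $(u,f)$ is attainable. By gradient invariance, closedness and density, we may assume that $u\in C_c^\infty([0,T]\times\R^3)$, $b\in C_c^\infty([0,T]\times G)$ and
\[
f=\partial_tu+(\curl u+b)\times u .
\]
Here $u$ is approximated in $C^1([0,T];H^3)$, and $b$ boundedly almost everywhere.

\textit{Step 1: Rods with circulation.} Let $\Lambda_3=\{y:y_1\in\Z,\ y_2\in\Z+\frac12\}$, and define $\Lambda_1,\Lambda_2$ by cyclic permutation. Their union $\Lambda$ consists of lines at mutual distance at least $\frac12$. Fix $\vartheta\in(0,\frac1{20})$. There are smooth periodic fields $V_k$ with $\curl V_k=e_k$ outside the $\vartheta$-neighbourhood of $\Lambda_k$. For instance, take $V_3=(-\partial_2\psi,\partial_1\psi,0)$, where $\Delta\psi=1-m$ on $\R^2/\Z^2$ and $m$ is a bump of mass one supported in the disc of radius $\vartheta$ around $(0,\frac12)$. For small $\ell>0$ put
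\[
v(t,x)=\ell\sum_{k=1}^3b_k(t,x)V_k(x/\ell).
\]

Let $G'\subset G$ be a finite union of closed cubes of a fixed grid, whose interior contains the spatial support of $b$. Then $\ell\Lambda\cap G'$ consists of finitely many segments at mutual distance at least $\ell/2$. Let $\mathcal N_j$ be the $j\vartheta\ell$-neighbourhood of their union, so that $|\mathcal N_4|\lesssim\vartheta^2$. Choose an open set $Z$ with $\mathcal N_1\subset Z\subset\mathcal N_2$ that consists of one smooth convex rod around each segment. Let $\mathcal O=\R^3\setminus\overline Z$. For small $\ell$ we have $Z\subset G$ and
\[
|v|+|\partial_tv|+|\curl v-b|\le C_\vartheta\ell\,\one_{G'}\qquad\text{in }\mathcal O .
\]

\textit{Step 2: Flow around the rods.} Let $\mathsf P_{\mathcal O}$ be the Helmholtz projection of the exterior domain $\mathcal O$, and let $w=\mathsf P_{\mathcal O}(u+v)$. This field is smooth on $[0,T]\times\overline{\mathcal O}$, divergence-free and tangent to $\partial\mathcal O$, and $\curl w=\curl(u+v)$. We claim that, uniformly in $t$,
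\begin{equation}\label{rods}
\norm{w-u}_{L^2(\mathcal O)}+\norm{\partial_t(w-u)}_{L^2(\mathcal O)}\le C\vartheta+C_\vartheta\ell .
\end{equation}
For $x\in\mathcal N_4$ let $\bar x$ be the nearest point on the segments, and set
\[
\Phi(x)=\bar x+\chi\Big(\frac{|x-\bar x|}{\vartheta\ell}-3\Big)(x-\bar x).
\]
Extended by the identity, $\Phi$ is Lipschitz with a universal constant. By the Piola identity, the bounded field $\operatorname{adj}(\nabla\Phi)\,u\circ\Phi$ is divergence-free. It equals $u$ outside $\mathcal N_4$. It vanishes in $\mathcal N_3$, where $\nabla\Phi$ has rank at most one. So it lies in the range of $\mathsf P_{\mathcal O}$, and $\norm{u-\mathsf P_{\mathcal O}u}_{L^2(\mathcal O)}\lesssim|\mathcal N_4|^{1/2}\lesssim\vartheta$. The same argument applies to $\partial_tu$, and \eqref{rods} follows. Consequently,
\[
\partial_tw+(w\cdot\nabla)w-\tfrac12\nabla|w|^2=\partial_tw+\curl w\times w
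\]
differs from $f$ by at most $C\vartheta+C_\vartheta\ell$ in $L^2(\mathcal O)$.

\textit{Step 3: Conclusion.} Outside a large ball, $w$ is a square integrable harmonic field with zero flux through spheres. We cut it off in a distant annulus and correct the divergence there with the Bogovskii operator \cite[Chapter III.3]{Galdi}. The change is arbitrarily small in $C^1([0,T];H^3)$. We then apply Lemma \ref{lem:slip} with $h$ small. This gives a divergence-free $U\in C_c^\infty([0,T]\times\mathcal O)$ with
\[
\norm{U-w}_{L^2(\mathcal O)}+\norm{\partial_t(U-w)+(U\cdot\nabla)U-(w\cdot\nabla)w}_{L^2(\mathcal O)}\le\vartheta\qquad\text{for all }t.
\]
Let $q$ be a smooth extension of $\frac12|w|^2$ to $[0,T]\times\R^3$. By Proposition \ref{prop:rest} and gradient invariance, the pair
\[
\big(U,\ \partial_tU+(U\cdot\nabla)U+(f+\nabla q)\one_Z-\nabla q\big)
\]
is attainable. Its force equals $f$ in $Z$, and $\norm u_{L^2(Z)}\lesssim\vartheta$. So its distance from $(u,f)$ is at most $C\vartheta+C_\vartheta\ell$. We let $\ell\to0$ and then $\vartheta\to0$.
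\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (a). By \eqref{Leray} the solutions are bounded in $L^\infty L^2$. Their uniform weak limit is weakly continuous with values in $H$ and starts at $u_0$. Inequality \eqref{energy} follows from \eqref{Leray} by lower semicontinuity.

Assume (b). Let $(\phi_k)$ be an orthonormal basis of $H$, and let $\mathsf P_n$ be the projection onto $H_n=\operatorname{span}\{\phi_1,\dots,\phi_n\}$. Choose $u_n\in C^1([0,T];H_n)$ with $\sup_t\norm{u_n-\mathsf P_nu}\le1/n$, and $f_n\in C([0,T];H_n)$ with $f_n\to\mathsf Pf$ in $L^2L^2$. Then $u_n\to u$ in $L^2L^2$, so $\int_0^t(f_n,u_n)\dd s\to\int_0^t(f,u)\dd s$ uniformly in $t$. By \eqref{energy} there are $\delta_n\to0$ such that
\[
m_n(t)=\norm{u_0}^2+\delta_n+2\int_0^t(f_n,u_n)\dd s-\norm{u_n(t)}^2>0\qquad\text{on }[0,T].
\]
We store the missing energy in the next mode by setting $\tilde u_n=u_n+\sqrt{m_n}\,\phi_{n+1}$. Then $\tilde u_n\neq0$ and $\frac{\mathrm d}{\mathrm dt}\norm{\tilde u_n}^2=2(f_n,\tilde u_n)$. By Proposition \ref{prop:sphere} and gradient invariance, the pair $(\tilde u_n,f_n+f-\mathsf Pf)$ is attainable.

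The functions $m_n$ are uniformly bounded and $m_n(0)\to0$. Hence $\tilde u_n(t)\rightharpoonup u(t)$ uniformly in $t$, and $\tilde u_n(0)\to u_0$ strongly. Letting $n=n_\eps\to\infty$ slowly gives (a) with regular solutions.

If \eqref{energy} is an equality, then $\norm{u(t)}$ is continuous, so $u\in C([0,T];H)$. In this case $u_n\to u$ and $m_n\to0$ uniformly, and the convergence is strong.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rest}]
By closedness we may assume that $g\one_Z=\sum_j\theta_j(t)^2e^j\one_{Q_j}(x)$ is a finite sum, where $e^j\in\R^3$, $\theta_j\in C_c^\infty(0,T)$, the $Q_j\subset Z$ are closed cubes, and the sets $\supp\theta_j\times Q_j$ are disjoint. Let $U_\eps$ be given by Lemmas \ref{lem:dAlembert} and \ref{lem:dist}, with pressure $P_\eps$ and force $F_\eps$. For small $\eps$ it vanishes on all $Q_j$. Let $(w_j,p_j)$ be given by Proposition \ref{prop:cube} for $Q_j$, $e^j$ and $\delta$. Set
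\[
u_\eps=U_\eps+\sum_j\theta_jw_j,\qquad p_\eps=P_\eps+\sum_j\theta_j^2p_j .
\]
The summands of $u_\eps$ have disjoint supports in space-time. So $u_\eps$ is a regular solution with force
\[
f_\eps=F_\eps+\sum_j\Big(\theta_j^2\big[(w_j\cdot\nabla)w_j+\nabla p_j\big]+\theta_j'w_j-\nu\theta_j\Delta w_j\Big).
\]
The distance of $(u_\eps,f_\eps)$ from the required pair is at most $C\delta+o(1)$, where $C$ depends only on the $\theta_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sphere}]
For $b\in L^\infty(\R^3;\R^3)$ let $A_bv=\mathsf P(b\times v)$. This is a bounded skew-adjoint operator on $H$. Apply Theorem \ref{thm:Coriolis} to a field $v\in C^1([0,T];H\cap H^3)$, with $b-\curl v$ in place of $b$. By gradient invariance and density we find that
\begin{equation}\label{control}
(v,\partial_tv+A_{b(t)}v)\ \text{ is attainable for all }v\in C^1([0,T];H),\ b\in C([0,T];L^\infty).
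\end{equation}

\textit{Step 1: The bracket condition.} Let $0\ne v\in H$. We claim that the vectors $A_bv$ and $[A_b,A_c]v$, with $b,c\in C_c^\infty(\R^3;\R^3)$, span a dense subspace of $v^\perp\subset H$. They lie in $v^\perp$ by skew-adjointness. Let $z\in H$ be orthogonal to all of them.

From $(z,b\times v)=0$ we get $v\times z=0$ almost everywhere. So $z=\varphi v$ on $E=\{v\neq0\}$ for a scalar function $\varphi$. Orthogonality to the brackets means that
\[
\big(\mathsf P(b\times z),c\times v\big)=\big(\mathsf P(b\times v),c\times z\big).
\]
Away from the diagonal, $\mathsf P$ has the kernel $\mathsf K(x-y)$, where
\[
\mathsf K(\xi)=\frac{3\,\xi\otimes\xi-|\xi|^2\,\mathrm{Id}}{4\pi|\xi|^5}
\]
is a symmetric invertible matrix. Taking $b$ and $c$ with disjoint supports, we obtain for almost all $(x,y)$ and all $b,c\in\R^3$
\[
(b\times z(x))\cdot\mathsf K(x-y)(c\times v(y))=(b\times v(x))\cdot\mathsf K(x-y)(c\times z(y)).
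\]
For $y\in E$ this says that $b\times(z(x)-\varphi(y)v(x))$ is orthogonal to the plane $\mathsf K(x-y)\,v(y)^\perp$ for every $b$. Two planes in $\R^3$ cannot be orthogonal subspaces. Hence $z(x)=\varphi(y)v(x)$ for almost all $(x,y)\in\R^3\times E$. Since $|E|>0$, the field $z$ is a constant multiple of $v$. This proves the claim.

\textit{Step 2: Choice of the controls.} Let $\eta>0$. By assumption, $(f-\partial_tu)(t)\in u(t)^\perp$. At each time, Step 1 approximates this vector by a finite combination with error less than $\eta$. By continuity, the same operators work at nearby times. A finite partition of unity in $t$ then gives $b_0,b_1,c_1,\dots,b_m,c_m\in C_c^\infty([0,T]\times\R^3)$ such that
\begin{equation}\label{bracket}
\sup_t\norm{\partial_tu+A_{b_0}u+\mathcal Bu-f}\le\eta,\qquad\mathcal B(t)=\sum_{j=1}^m[A_{b_j(t)},A_{c_j(t)}].
\end{equation}

\textit{Step 3: Fast oscillations.} Define
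\[
X(t,s)=\sum_{j=1}^m\sqrt{2/j}\,\big(\cos(js)A_{b_j(t)}+\sin(js)A_{c_j(t)}\big).
\]
The mean of $(\partial_sX)X$ over a period in $s$ is $-\mathcal B$. So there is a smooth operator-valued function $Y(t,s)$, periodic in $s$, with $\partial_sY=(\partial_sX)X+\mathcal B$. We evaluate all these operators at $s=t/\delta^2$ and set $u^\delta=(1+\delta X+\delta^2Y)u$. Then $u^\delta\to u$ uniformly as $\delta\to0$, and
\begin{align*}
\partial_tu^\delta+(A_{b_0}-\delta^{-1}\partial_sX)u^\delta
&=\partial_tu+A_{b_0}u+\big(\partial_sY-(\partial_sX)X\big)u+O(\delta)\\
&=\partial_tu+A_{b_0}u+\mathcal Bu+O(\delta)
\end{align*}
in $C([0,T];H)$. The operator $A_{b_0}-\delta^{-1}\partial_sX$ is of the form $A_{b(t)}$. By \eqref{control}, $u^\delta$ and the left-hand side form an attainable pair. We conclude by \eqref{bracket} and closedness, letting $\delta\to0$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Euler}]
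\textit{Step 1: Relative energy inequality.} Take $z$ from Lemma \ref{lem:Hopf}, and set $\check u=u-z$ and $v=u_\eps-\check u$. The field $\check u$ is divergence-free and vanishes near the holes. It is an admissible test function for \eqref{NS}, as one sees by approximating $u$ with compactly supported fields. Testing with $\check u$ and using \eqref{Leray}, we get
\[
\tfrac12\norm{v(t)}^2+\nu\int_0^t\norm{\nabla v}^2\dd s\le\tfrac12\norm{v(0)}^2+\int_0^t\Big[\big(f_\eps-\partial_t\check u-(u_\eps\cdot\nabla)\check u,v\big)-\nu(\nabla\check u,\nabla v)\Big]\dd s .
\]
By the Euler equations and integration by parts, the integrand equals $I_1+I_2+I_3$, where
\begin{align*}
I_1&=\big(f_\eps-f+\nu\Delta u+\partial_tz+(z\cdot\nabla)u-(v\cdot\nabla)u,\ v\big),\\
I_2&=-\big((v\cdot\nabla)v,z\big),\\
I_3&=-\big((\check u\cdot\nabla)v,z\big)+\nu(\nabla z,\nabla v).
\end{align*}

\textit{Step 2: Bounding $I_1$, $I_2$ and $I_3$.} We choose $L=L_0+C_1a/\nu$, with $C_1$ so large that \eqref{Hopf2} gives $|I_2|\le\frac\nu2\norm{\nabla v}^2$. By \eqref{Hopf1},
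\begin{align*}
|I_1|&\le\norm{f_\eps-f}\,\norm v+C\big(\norm v^2+\nu^2+na^3e^{6L}\big),\\
|I_3|&\le\frac\nu2\norm{\nabla v}^2+Cn\Big(\frac{a^3}\nu+a\nu\Big)e^{8L}.
\end{align*}
Since $a^3\le a^3/\nu=a\nu(a/\nu)^2$, all terms containing $n$ are bounded by $Cna\nu e^{Ca/\nu}$. The same bound holds for $\norm z^2=\norm{v-(u_\eps-u)}^2$. Gr\"onwall's inequality finishes the proof.
\end{proof}

\end{document}
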